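\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathbf e}
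\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}

\title{Uniformly Efficient Volatility Estimation under Jumps of Unbounded Variation: From No Jumps to No Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An estimator of integrated volatility is usually called efficient under stable-like jumps if it has the variance $2\int\sigma^4$ of the continuous model. This limit treats the jumps as negligible over one sampling interval, which they often are not. In a standard design with five-minute data, we show that the Cram\'er--Rao variance can exceed it by a factor of more than 200. We solve the efficiency problem for every relative size of the Brownian and jump parts. For It\^o semimartingales with stochastic volatility, stochastic and asymmetric jump intensities, leverage, and an unknown index $Y\in(1,2)$, we construct one estimator whose error, normalized by the information bound at the actual sampling frequency, is asymptotically standard normal. This holds uniformly from the model without jumps to the model without diffusion. We prove a matching local asymptotic minimax bound and obtain uniformly valid confidence intervals. The estimator also gives a test of the pure-jump hypothesis that detects a Brownian variance of order $n^{1/2-2/Y}$ and attains the asymptotic power envelope in the L\'evy case.
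\end{abstract}

\section{Introduction}

Separating diffusive volatility from jumps is a central problem of high-frequency statistics. An It\^o semimartingale $X$ with continuous martingale part $\int\sigma_t\,dW_t$ is observed at the times $t_i=ih$, $0\le i\le n$, where $h=1/n$. The target is the integrated volatility
\[
IV=\int_0^1\sigma_t^2\,dt .
\]
If the jump activity index is below $1$, the truncated realized quadratic variation (TRQV) of Mancini \cite{Ma} converges at rate $\sqrt n$ with variance $2\int_0^1\sigma_t^4dt$, as if there were no jumps (see \cite{JP}).

For jumps of unbounded variation, Jacod and Rei{\ss} \cite{JR} showed that the rate $\sqrt n$ cannot be reached without structural assumptions. The usual assumption is that the small jumps resemble those of a stable process with unknown index $Y\in(1,2)$ and intensities $C^\pm$. Jacod and Todorov \cite{JT} debiased a local characteristic function estimator and recovered the variance $2\int\sigma^4$ when $Y<3/2$ or the jumps are symmetric. Mies \cite{Mi} covered every $Y$ for L\'evy processes. Boniece, Figueroa-L\'opez and Han debiased the TRQV twice and reached $Y<8/5$ without symmetry, first for L\'evy processes \cite{BFH} and then for semimartingales \cite{BFH2}. The Fisher information of such models and efficient estimation of their jump parameters are studied in \cite{AJ08,BC,BM}.

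These results on volatility keep the law of $X$ fixed, with $\sigma>0$. The size of the jumps relative to the Brownian part over one sampling interval,
\begin{equation}\label{ratio}
a=(C^++C^-)\,\sigma^{-Y}h^{1-Y/2},
\end{equation}
then tends to zero, and this is why the jumps cost nothing in the limit. But $a$ decays very slowly, like $h^{0.15}$ when $Y=1.7$. Take stable jumps with the parameters of the Monte Carlo study in \cite{BFH} and $\sigma=0.2$. We show in Section \ref{s:size} that the Cram\'er--Rao variance is at least $13$ times $2\sigma^4$ when $Y=1.5$, and at least $230$ times $2\sigma^4$ when $Y=1.7$. Extending the range of $Y$ for which the classical limit holds therefore leaves the basic question open: how precisely can volatility be estimated at a given sampling frequency, and by which estimator?

We answer this question by requiring efficiency uniformly in the ratio \eqref{ratio}. Da and Xiu \cite{DX} took a similar view of the size of microstructure noise. Our benchmark is the information bound $V_n$ of the Gaussian--stable convolution at the actual step $h$, with the drift, the intensities and the index all unknown. We prove three results.
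\begin{enumerate}
\item One estimator satisfies $\sqrt{n/V_n}\,(\wh{IV}-IV)\to\cN(0,1)$ whether the jumps are absent, small, comparable to the diffusion, or dominant. The bound $V_n$ can be estimated consistently (Theorem \ref{t:upper}).
\item No estimator does better in the local asymptotic minimax sense, in any of these regimes (Theorem \ref{t:lower}).
\item The limit theorem includes $\sigma\equiv0$. It yields a test for a Brownian component with detection boundary $n^{1/2-2/Y}$, which attains the power envelope in the L\'evy case (Corollary \ref{c:test}). For earlier tests see \cite{AJ10,CM,KLJ,Re}.
\end{enumerate}
To our knowledge, no earlier estimator of $IV$ is known to be efficient outside the regime $a\to0$.

The construction can be motivated as follows. After rescaling, an increment has approximately the characteristic exponent
\[
\psi(u)=-\ii bu+cu^2/2+\alpha u^Y,\qquad u\ge0,\quad \alpha\in\bC .
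\]
The methods of \cite{JT,BFH} use frequencies $u\to0$, or thresholds of order $1/u$. The jumps then add a variance of order $|\alpha|u^{Y-4}$, which is harmless only if $\alpha\to0$. When $\alpha$ is not small, information about $c$ is spread over all frequencies. For asymmetric jumps it also lies in the phase of the characteristic function. We therefore estimate the whole complex exponent on short blocks. We combine the frequencies with weights that minimize the variance subject to cancelling $b$ and $\alpha$ locally in time and the error in $Y$ globally.

Two difficulties arise. First, the phase is exposed to the leverage effect at the critical order $n^{-1/2}$. We show that the bias within increments is cancelled by an interaction between increments that the logarithm creates (Proposition \ref{p:expansion}). Second, $Y$ becomes unidentified as $\alpha\to0$, and the weights must be controlled through this degeneration.

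Several ingredients are borrowed. Local log-characteristic functions and our first debiasing step come from \cite{JT}. Efficient weighting of characteristic functions for i.i.d.\ data is due to Feuerverger and McDunnough \cite{FM}, and its regularized form to Carrasco and Florens \cite{CF}. Ilow and Hatzinakos \cite{IlH} fitted Gaussian--stable convolutions to i.i.d.\ data by characteristic functions. The jackknife was used for volatility functionals by Li, Liu and Xiu \cite{LLX}.

Section \ref{s:setting} describes the model and the bound. Section \ref{s:main} gives the estimator and the main results. Section \ref{s:size} evaluates the bound in the design of \cite{BFH}. The proofs are in three appendices.

\section{Setting and background}\label{s:setting}

For each $n$, let $X=X^n$ be an It\^o semimartingale on a fixed space $(\Omega,\cF,(\cF_t),\bP)$. Its continuous martingale part is $\int\sigma_t\,dW_t$ with $\sigma_t\ge0$. The Brownian motion $W$ does not depend on $n$, but everything else may. The jump measure has compensator $dt\,(\nu_t+R_t)(dx)$, where
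\[
\nu_t(dx)=\big(C^+_t\mathbf 1_{\{x>0\}}+C^-_t\mathbf 1_{\{x<0\}}\big)|x|^{-1-Y}dx ,
\]
$Y$ is nonrandom, and $R_t$ is a signed kernel with $\int(|x|\wedge1)|R_t|(dx)<\infty$. We define the drift $\mu_t$ by writing the spot characteristic exponent of $X$ as
\[
-\ii\mu_tu+\tfrac12\sigma_t^2u^2+\int(1-e^{\ii ux}+\ii ux)\,\nu_t(dx)+\int(1-e^{\ii ux})\,R_t(dx).
\]
Let $s_n>0$ be the order of magnitude of one increment. It is not known to the statistician. Put
\[
b_t=\frac{h\mu_t}{s_n},\quad c_t=\frac{h\sigma_t^2}{s_n^2},\quad a^\pm_t=\frac{hC^\pm_t}{s_n^Y},\quad
\alpha_t=-\Gamma(-Y)\big(a^+_te^{-\ii\pi Y/2}+a^-_te^{\ii\pi Y/2}\big).
\]
Write $\eta_t=(b_t,c_t,\re\alpha_t,\im\alpha_t)\in\bR^4$ and $\theta_t=(\eta_t,Y)$. For a parameter $\theta$ of this form, let
\begin{equation}\label{psi}
\psi_\theta(u)=-\ii bu+cu^2/2+\alpha u^Y\quad(u\ge0),\qquad \psi_\theta(-u)=\ol{\psi_\theta(u)} .
\end{equation}
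Let $P_\theta$ be the law with characteristic function $e^{-\psi_\theta}$. It is the law of $Z=b+G+S$, where $G\sim\cN(0,c)$ and $S$ is an independent strictly stable variable.

\begin{assumption}\label{as}
There are constants $\Lambda\ge1$ and $\delta\in(0,1/2)$, and numbers $s_n>0$ and $\lambda_n\in[0,1]$, such that the following hold.
\begin{itemize}
\item[(i)] $Y\in[1+\delta,2-\delta]$, $\ |b_t|\vee c_t\le\Lambda$, $\ \lambda_n/\Lambda\le a^\pm_t\le\Lambda\lambda_n$, and $c_t+\lambda_n\ge1/\Lambda$.
\item[(ii)] $h\int(|x/s_n|\wedge1)\,|R_t|(dx)\le\Lambda n^{-1/2-\delta}$.
\item[(iii)] $\eta$ is the sum of an adapted process with $\Lambda$-Lipschitz paths and a martingale $M$. The process $\langle M^c\rangle$ and the compensator of $\sum|\Delta M|^{2-\delta}$ have $\Lambda$-Lipschitz paths. The leverage coefficient $\beta_t=\sqrt{c_t}\,d\langle M^c,W\rangle_t/dt$ satisfies $\int_0^{1-r}\bE|\beta_{t+r}-\beta_t|\,dt\le\Lambda r^\delta$ for $0<r<1$.
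\item[(iv)] Every subsequence has a further subsequence along which $\lambda_n$ and $Y$ converge and $\eta_t$ converges in probability for each $t$.
\end{itemize}
\end{assumption}

The diffusion dominates when $\lambda_n\to0$, and the jumps dominate when $c_t\to0$. Both $\lambda_n=0$ and $c\equiv0$ are allowed. Condition (iv) is automatic for deterministic coefficients. Here are the two main examples.

\emph{The L\'evy model of \cite{BFH}, with any sequence $\sigma=\sigma_n\ge0$.} Take $s_n=\sigma\sqrt h\vee h^{1/Y}$ and $\lambda_n=h/s_n^Y$. In that model $|R|$ is bounded by a multiple of $|x|^{-Y}\mathbf 1_{\{|x|\le1\}}dx$ plus a finite measure. The left side of (ii) is therefore $O(h^{1/Y})$. This includes CGMY jumps.

\emph{Stochastic coefficients.} Suppose that $(\mu,\sigma^2,C^+,C^-)$ are fixed bounded processes with the regularity in (iii), and that the last three are bounded away from zero. Suppose also that $\int(|x|^r\wedge1)|R_t|(dx)$ is bounded for some $r<Y/2$. Multiply the Brownian integral by any sequence $\epsilon_n\in[0,1]$. Then the assumption holds with $s_n=\epsilon_n\sqrt h\vee h^{1/Y}$. If $\epsilon_n\equiv1$, then $r<1$ is enough.

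We now define the bound. When $a^\pm>0$, the family $P_\theta$ has a finite, continuous and nonsingular $5\times5$ Fisher information matrix $I(\theta)$, also at $c=0$ (Lemma \ref{l:fisher}). Let $\ee=(0,1,0,0)^\top$. If $\lambda_n>0$, set
\begin{equation}\label{V}
\cV_n=\sup_{g,y}\frac{\big(\int_0^1\ee^\top g_t\,dt\big)^2}{\int_0^1(g_t,y)^\top I(\theta_t)(g_t,y)\,dt},\qquad V_n=\Big(\frac{s_n^2}{h}\Big)^2\cV_n ,
\end{equation}
where $g\in L^2([0,1];\bR^4)$ and $y\in\bR$. If $\lambda_n=0$, set $\cV_n=2\int_0^1c_t^2dt$. Partition $I$ according to $(\eta,Y)$. Maximizing in \eqref{V} gives
\begin{equation}\label{V2}
\cV_n=\int_0^1v^*(\theta_t)dt+\frac{\big(\int_0^1D^*(\theta_t)dt\big)^2}{\int_0^1J^*(\theta_t)dt},
\end{equation}
where $v^*=\ee^\top I_{11}^{-1}\ee$, $D^*=\ee^\top I_{11}^{-1}I_{12}$ and $J^*=I_{22}-I_{21}I_{11}^{-1}I_{12}$. The second term is the price of not knowing $Y$.

Changing $s_n$ only reparametrizes the directions $(g,y)$, so $V_n$ does not depend on the choice of $s_n$. For a L\'evy process with $R=0$, the number $V_n/n$ is exactly the Cram\'er--Rao bound for $\sigma^2$ at sample size $n$ when $(\mu,\sigma^2,C^+,C^-,Y)$ is unknown.

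\section{Main results}\label{s:main}

We write $x_n\ll y_n$ if $x_n/y_n\to0$. Let $k=2\lceil n^{2/5}\rceil$. Choose powers of two $L=L_n$ and integers $m=m_n$ such that
\begin{equation}\label{tuning}
1\ll L^2\ll\log m\ll\log n .
\end{equation}
Let $\Delta_i^nX=X_{t_i}-X_{t_{i-1}}$, let $\wh s$ be the median of $|\Delta_1^nX|,\dots,|\Delta_k^nX|$, and put $Z_i=\Delta_i^nX/\wh s$. Split the remaining increments into $m$ consecutive \emph{periods}. Each period consists of $\lfloor(n-k)/(mk)\rfloor$ \emph{blocks} of $k$ increments, and any leftover increments are discarded. We use the frequencies $\cU=\{p/L:1\le p\le L^2\}$.

\paragraph{Local exponents.} For a block or half-block $B$, let $\wh\phi_B(u)=|B|^{-1}\sum_{i\in B}e^{\ii uZ_i}$. With $\Log$ the principal logarithm, put
\[
\wh\psi_B(p/L)=-\sum_{q=1}^p\Log\frac{\wh\phi_B(q/L)}{\wh\phi_B((q-1)/L)}
\]
if $\min_\cU|\wh\phi_B|\ge1/n$, and $\wh\psi_B=0$ otherwise. Let $B'$ and $B''$ be the two halves of a block $B$. Define $\wh\Psi_l$ as the average, over the blocks of period $l$, of
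\[
2\wh\psi_B-\tfrac12\big(\wh\psi_{B'}+\wh\psi_{B''}\big).
\]
Set $\wh c_l(u)=2u^{-2}\re\wh\Psi_l(u)$ and $\wh c(u)=m^{-1}\sum_l\wh c_l(u)$.

\paragraph{First debiasing step.} Let $\Delta_j=\wh c(2^{j+1}/L)-\wh c(2^j/L)$. Let $\wh\rho$ be the point of $[1/2,1-1/L]$ closest to $\Delta_1/\Delta_0$, with $\wh\rho=1/2$ if $\Delta_0=0$. It estimates $\rho=2^{Y-2}$. Put
\begin{equation}\label{step1}
\wt c\,'=\wh c(1/L)+\frac{\Delta_0}{1-\wh\rho},\qquad \wt v\,'=\frac2m\sum_{l=1}^m\wh c_l(1)^2 .
\end{equation}
Apart from the clipping of $\wh\rho$, this is the debiasing formula of \cite{JT,BFH}.

\paragraph{Second debiasing step.} Identify $\bC^\cU$ with $\bR^{2L^2}$, so that $w\cdot z=\re\sum_u\ol{w(u)}z(u)$. Let $A$ be the real matrix whose four columns are the functions $-\ii u$, $u^2/2$, $u^Y$ and $\ii u^Y$. Let $d$ be the function $\alpha u^Y\log u$. Thus $\psi_\theta=A\eta$ and $\partial_Y\psi_\theta=d$.

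Let $\Sigma(\theta)$ be the covariance matrix under $P_\theta$ of the centered vector $\xi(u)=e^{\ii uZ+\psi_\theta(u)}-1$, $u\in\cU$. It is given explicitly by
\begin{equation}\label{cov}
\bE\,\xi(u)\xi(u')=e^{\psi_\theta(u)+\psi_\theta(u')-\psi_\theta(u+u')}-1,\qquad u,u'\in\pm\cU .
\end{equation}
We use this formula also when $\theta$ is not the parameter of a probability law. Put $\Sigma_L=\Sigma+L^{-8}\mathrm{Id}$ and $F=A^\top\Sigma_L^{-1}A$, and define the following functions of $\theta$:
\begin{equation}\label{weights}
\begin{gathered}
w^{(1)}=\Sigma_L^{-1}AF^{-1}\ee,\qquad w^{(2)}=\Sigma_L^{-1}\big(d-AF^{-1}A^\top\Sigma_L^{-1}d\big),\\
v=\ee^\top F^{-1}\ee,\qquad D=w^{(1)}\cdot d,\qquad J=w^{(2)}\cdot d .
\end{gathered}
\end{equation}
As pilot estimates, take $\wt Y=2+\log_2\wh\rho$ and $\wt\theta_l=(\wt\eta_l,\wt Y)$, where $\wt\eta_l$ solves the linear equations $\psi_{\wt\theta_l}(u)=\wh\Psi_l(u)$, $u=1,2$. Put $\wt\theta_0=\wt\theta_1$. Evaluate \eqref{weights} at $\wt\theta_{l-1}$ to get $\wt w^{(1)}_l,\wt w^{(2)}_l,\wt v_l,\wt D_l,\wt J_l$. With $\wt\kappa=\sum_l\wt D_l/\sum_l\wt J_l$, set
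\begin{equation}\label{step2}
\wt c\,''=\frac1m\sum_{l=1}^m\big(\wt w^{(1)}_l-\wt\kappa\,\wt w^{(2)}_l\big)\cdot\wh\Psi_l,\qquad
\wt v\,''=\frac1m\sum_{l=1}^m\big(\wt v_l+\wt\kappa^2\wt J_l\big).
\end{equation}

The second step is skipped when the jumps are too weak to matter. Let $(\wt c,\wt v)=(\wt c\,',\wt v\,')$ if $\wh c(1)-\wh c(2)\le L^{-8}$, and $(\wt c,\wt v)=(\wt c\,'',\wt v\,'')$ otherwise. Our estimators are
\[
\wh{IV}=n\wh s^{\,2}\,\wt c,\qquad \wh V=(n\wh s^{\,2})^2\,\wt v .
\]
They may be given arbitrary values when a required inverse does not exist, an event whose probability tends to zero. They involve only linear algebra and need no stable densities.

\begin{theorem}\label{t:upper}
Suppose that Assumption \ref{as} and \eqref{tuning} hold. Then $\cV_n$ lies between two positive constants that depend only on $\Lambda$ and $\delta$. Moreover,
\[
\sqrt{n/V_n}\,\big(\wh{IV}-IV\big)\longrightarrow\cN(0,1)\quad\text{stably in law},\qquad \wh V/V_n\stackrel{\bP}{\longrightarrow}1,
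\]
and the normal limit is independent of $\cF$.
\end{theorem}

The theorem holds along every admissible sequence, so the convergence is uniform. For example, let $\Phi$ be the standard normal distribution function. In the model of \cite{BFH}, with any $Y\in(1,2)$,
\[
\sup_{\sigma\ge0}\ \sup_{x\in\bR}\Big|\bP_\sigma\Big(\sqrt{n/\wh V}\,(\wh{IV}-\sigma^2)\le x\Big)-\Phi(x)\Big|\longrightarrow0,
\]
and the error is of exact order $n^{-1/2}(\sigma^2+n^{1-2/Y})$. Whenever $\lambda_n\to0$, the bound $V_n$ is equivalent to the classical variance $2\int_0^1\sigma_t^4dt$ (Lemma \ref{l:low}).

Next we show that $V_n$ cannot be improved. Fix a sequence satisfying Assumption \ref{as} with $R=0$ and deterministic $\eta$, and let $V_n$ be its bound. Let $\cP_n(r)$ be the set of laws with $R=0$, index $Y+y/\sqrt n$, and coefficients
\[
(b_t,c_t,\alpha_t)+n^{-1/2}\big(g^b_t,\,g^c_t,\,\lambda_ng^\alpha_t\big)
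\]
on the same scale $s_n$. Here $|y|+\|g\|_\infty+\mathrm{Lip}(g)\le r$, and the perturbed variance must be nonnegative.

\begin{theorem}\label{t:lower}
Let $\cL$ be a bounded, continuous, even loss function that is nondecreasing on $[0,\infty)$, and let $N\sim\cN(0,1)$. Every sequence of estimators $T_n$ satisfies
\[
\lim_{r\to\infty}\liminf_{n\to\infty}\sup_{P\in\cP_n(r)}\bE_P\,\cL\Big(\sqrt{n/V_n}\,\big(T_n-IV(P)\big)\Big)\ge\bE\,\cL(N).
\]
For $T_n=\wh{IV}$, the supremum converges to $\bE\,\cL(N)$ for every $r$.
\end{theorem}

\begin{corollary}\label{c:test}
Let $z=\Phi^{-1}(1-\gamma)$, and reject the hypothesis $\sigma\equiv0$ when $\sqrt{n/\wh V}\,\wh{IV}>z$.
\begin{itemize}
\item[(a)] Under Assumption \ref{as}, the rejection probability tends to $\gamma$ if $\sigma\equiv0$. It tends to $1$ if $\sqrt n\int_0^1c_tdt\to\infty$ in probability.
\item[(b)] Consider a L\'evy process with $R=0$ and fixed $\mu$, $C^\pm>0$ and $Y\in(1,2)$. Let $V_n^0$ be its bound at $\sigma=0$, which is a constant times $n^{2-4/Y}$. Against $\sigma_n^2=\tau\sqrt{V^0_n/n}$ with $\tau>0$, the power tends to $\Phi(\tau-z)$.
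\item[(c)] No test has larger limiting power in (b) if its asymptotic level is at most $\gamma$ along all sequences of stable L\'evy processes with drift that satisfy Assumption \ref{as}.
\end{itemize}
\end{corollary}

\begin{remark}
The lower bound is proved for deterministic coefficients. For random coefficients, efficiency means that the same functional of the coefficient path is attained, which is the usual convention for $2\int\sigma^4$. We keep $Y$ away from $1$ and $2$, we require the two stable intensities to be of the same order, and we do not treat microstructure noise. Condition \eqref{tuning} is asymptotic, and we do not study the choice of $L$ and $m$ in finite samples.
\end{remark}

\section{The size of the bound in a CGMY design}\label{s:size}

The following inequality holds for every $n$. It shows how far $V_n$ can be from its classical limit.

\begin{proposition}\label{p:size}
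Let $X$ be a L\'evy process with $\sigma>0$, $C^+=C^->0$ and $Y\in(1,2)$, and let $a$ be as in \eqref{ratio}. For every $\tau>0$,
\begin{equation}\label{size}
\frac{V_n}{2\sigma^4}\ge1+\frac{2a\tau^{4-Y}}{(2-Y)^4}\Bigg(\frac1Y+a\tau^{-Y}\sum_{j\ge4,\ j\text{ even}}\frac{j^2\tau^{2j}}{(j-Y)^4\,j!}\Bigg)^{-1}.
\end{equation}
\end{proposition}

The sum is at most $e^{\tau^2}$. Taking $\tau^2=\frac12\log(1/a)$ shows that, for a fixed process, the excess over $2\sigma^4$ decays no faster than $n^{-(1-Y/2)}(\log n)^{2-Y/2}$.

The Monte Carlo study of \cite{BFH} uses CGMY jumps with $C^\pm=0.028$ and one year of five-minute data, so that $n=19656$. Table \ref{tab} evaluates \eqref{size} for these values. The bound $V_n$ depends only on the stable part of the L\'evy measure. It is the exact Cram\'er--Rao variance of the model without tempering.

\begin{table}[ht]
\centering
\begin{tabular}{ccccc}
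\hline
& $Y=1.25$ & $Y=1.35$ & $Y=1.5$ & $Y=1.7$\\
\hline
$\sigma=0.2$ & 1.5 & 2.7 & 13 & 230\\
$\sigma=0.4$ & 1.2 & 1.7 & 5.8 & 100\\
\hline
\end{tabular}
\caption{Lower bounds for $V_n/(2\sigma^4)$ from \eqref{size} with $\tau=2$, rounded down.}\label{tab}
\end{table}

For $\sigma=0.2$ and $Y=1.7$, the classical formula gives a relative standard deviation of $1\%$, while the information bound is above $15\%$. This is consistent with the large biases that \cite{BFH} reports for all estimators in this case.

\appendix

\section{Proofs of the main results}\label{a:main}

Throughout, $K$ denotes a constant that does not depend on $n$, and $\cK$ denotes a quantity of the form $e^{KL^2}$. Both may change from line to line. By \eqref{tuning}, $\cK m^{-\gamma}\to0$ and $\cK m^Kn^{-\gamma}\to0$ for every $\gamma>0$. We write $\bE_t$ for conditional expectation given $\cF_t$.

For $t\in[t_{i-1},t_i]$, define
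\[
\cE_t(u)=\exp\Big\{\frac{\ii u(X_t-X_{t_{i-1}})}{s_n}+n\int_{t_{i-1}}^t\psi_{\theta_r}(u)\,dr+\int_{t_{i-1}}^t\!\int(1-e^{\ii ux/s_n})R_r(dx)\,dr\Big\}.
\]
On each such interval this is a local martingale started at $1$. It is bounded by $\cK$ for $|u|\le2L$, so it is a martingale. Let $1+N_i(u)$ be its terminal value. Then $N_i$ is a martingale difference, and
\begin{equation}\label{identity}
e^{\ii u\Delta_i^nX/s_n}=\big(1+N_i(u)\big)e^{-\Psi_i(u)-\varrho_i(u)},\qquad \Psi_i=n\int_{t_{i-1}}^{t_i}\psi_{\theta_t}dt,\qquad|\varrho_i|\le\cK n^{-1/2-\delta}.
\end{equation}
Let $\bar\theta_l$ be the time average of $\theta_t$ over period $l$, and let $\bar\theta_0=\theta_{t_k}$. Let $\zeta_l\in\bC^\cU$ be the average of the $N_i$ over period $l$. By Assumption \ref{as}(iii),
\begin{equation}\label{osc}
\bE|\theta_t-\bar\theta_{l-1}|\le Km^{-1/2}\quad\text{for $t$ in period $l$}.
\end{equation}
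The periods miss a set of length $O(mkh)$. Hence $\bar c:=m^{-1}\sum_{l\ge1}\bar c_l=\int_0^1c_tdt+o(n^{-1/2})$.

Call $w=(w_1,\dots,w_m)$ \emph{admissible} if $|w_l|\le\cK$ and $w_l$ is measurable at the start of period $l$. Put
\[
\cZ(w)=\frac{\sqrt n}m\sum_{l=1}^mw_l\cdot\zeta_l,\qquad \|w\|^2=\frac1m\sum_{l=1}^mw_l^\top\Sigma(\bar\theta_{l-1})w_l .
\]
Let $r_u$ be the weight with $r_u\cdot z=2u^{-2}\re z(u)$. Define
\begin{equation}\label{w0}
w^{(0)}_u=\sum_{j=0}^2\pi_jr_{2^ju},\qquad\text{where}\quad \sum_{j=0}^2\pi_jx^j=\frac{(x-\rho)^2}{(1-\rho)^2}.
\end{equation}
Finally, $u_*$ is the smallest point of $\cU$ that is at least $\lambda_n^{1/8}$, and $w^{(0)}=w^{(0)}_{u_*}$.

\begin{proof}[Proof of Theorem \ref{t:upper}]
The upper bound on $\cV_n$ follows from Lemma \ref{l:low}(c). So does the lower bound when $\lambda_n\le1/(2\Lambda)$. For larger $\lambda_n$, it follows from Lemma \ref{l:fisher} and compactness.

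It suffices to prove the two limits along a subsequence as in Assumption \ref{as}(iv) on which $\lambda_nL^8$ also converges in $[0,\infty]$. Denote the limits of $\lambda_n$ and $\theta_t$ by $\lambda_\infty$ and $\theta^\infty_t$. By boundedness, $\theta\to\theta^\infty$ also in $L^1(dt\otimes\bP)$.

\medskip\noindent\textbf{Step 1: the scale.}
Apply \eqref{identity} at a fixed $u$. The empirical characteristic function of $\Delta_i^nX/s_n$, $i\le k$, converges in probability to that of $P_{\theta_0^\infty}$. This law has a positive density and belongs to a compact family. Hence $\wh s/s_n$ converges in probability to a variable with values in some interval $[1/K,K]$.

Clip $\wh s/s_n$ to $[1/(2K),2K]$. With probability tending to one this changes nothing. The clipped ratio is $\cF_{t_k}$-measurable and converges in probability. Rescaling by it therefore preserves Assumption \ref{as} on $[t_k,1]$, with the same $\lambda_n$ and a larger $\Lambda$. The quantities $IV$ and $V_n$ do not depend on the scale. So we may assume $\wh s=s_n$, and we must prove that
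\begin{equation}\label{goal}
\sqrt{n/\cV_n}\,(\wt c-\bar c)\to\cN(0,1)\ \text{ stably},\qquad \wt v-\cV_n\stackrel{\bP}{\to}0 .
\end{equation}

\noindent\textbf{Step 2: the first estimator when $\lambda_nL^8$ is bounded.}
Let $\bar\alpha=m^{-1}\sum_{l\ge1}\bar\alpha_l$. By Proposition \ref{p:expansion}, for $j=0,1,2$,
\[
\wh c(2^j/L)=\bar c+2L^{2-Y}\re\bar\alpha\;\rho^j+e_j,\qquad \sqrt n\,e_j=-\cZ(r_{2^j/L})+O_P(L^2n^{-\delta'}).
\]
By Lemma \ref{l:low}(b), $\|r_{2^j/L}-w^{(0)}\|\le KL^{-2}$. Proposition \ref{p:clt}(a) then gives $\sqrt n\,e_j=-\cZ(w^{(0)})+O_P(L^{-2})$. In particular, $\epsilon:=|e_1-e_0|+|e_2-e_1|=O_P(n^{-1/2}L^{-2})$.

For large $n$ we have $\rho\in[1/2,1-1/L]$, so $|\Delta_0|\,|\wh\rho-\rho|\le|\Delta_1-\rho\Delta_0|\le\epsilon$. Therefore
\[
\wt c\,'-\bar c=e_0+\frac{e_1-e_0}{1-\rho}+\frac{\Delta_0(\wh\rho-\rho)}{(1-\rho)(1-\wh\rho)}=e_0+O(L\epsilon).
\]
Also $\max_l|\wh c_l(1)-\bar c_l|\to0$ in probability. We conclude that
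\begin{equation}\label{first}
\sqrt n\,(\wt c\,'-\bar c)=-\cZ(w^{(0)})+o_P(1),\qquad \wt v\,'=2\int_0^1c_t^2dt+o_P(1).
\end{equation}

\noindent\textbf{Step 3: the second estimator when $\lambda_nL^8$ is bounded away from zero.}
The decomposition in Step 2 still holds, now with $e_j=O_P(\cK n^{-1/2})$. With probability tending to one, $|\Delta_0|\ge\lambda_n/K$. Also $\max_l|\zeta_l|=O_P(\cK mn^{-1/2})$. Hence
\begin{equation}\label{pilot}
\wt Y-Y=O_P(\cK n^{-1/2}),\qquad\max_{1\le l\le m}|\wt\theta_l-\bar\theta_l|=O_P(\cK mn^{-1/2}).
\end{equation}
By Lemma \ref{l:gls}(a), the quantities $\Sigma_L^{-1}$, $F^{-1}$ and $1/J$ are bounded by $\cK$ at the parameters allowed by Assumption \ref{as}(i). It follows that $1/J$ and the functions in \eqref{weights} are bounded by $\cK$, and are $\cK$-Lipschitz, on the ball of radius $n^{-1/4}$ around each such parameter.

Put $\wt w_l=\wt w^{(1)}_l-\wt\kappa\wt w^{(2)}_l$. By construction, $A(\wt Y)^\top\wt w_l=\ee$ and $\sum_l\wt w_l\cdot d(\wt\theta_{l-1})=0$. Expanding $\psi_{\bar\theta_l}$ in the index around $\wt Y$ gives
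\[
\frac1m\sum_l\wt w_l\cdot\psi_{\bar\theta_l}-\bar c=\frac{Y-\wt Y}m\sum_l\wt w_l\cdot\big(d(\bar\eta_l,\wt Y)-d(\wt\eta_{l-1},\wt Y)\big)+O_P(\cK/n).
\]
By \eqref{osc} and \eqref{pilot}, this is $O_P(\cK m^{-1/2}n^{-1/2})$.

Let $w^{(1)}_l,w^{(2)}_l,v_l,D_l,J_l$ be the values of \eqref{weights} at $\bar\theta_{l-1}$. These weights are admissible. Let $\bar v,\bar D,\bar J$ be the averages over $l$, and let $\kappa=\bar D/\bar J$. By \eqref{pilot}, the estimated quantities differ from these by $O_P(\cK mn^{-1/2})$, uniformly in $l\ge2$. In particular, $\wt\kappa-\kappa=O_P(\cK/m)$. The noise of period $1$ contributes at most $\cK m^{-1}|\zeta_1|=O_P(\cK m^{-1/2}n^{-1/2})$. Since $\cZ(w^{(2)})=O_P(\cK)$, Proposition \ref{p:expansion} yields
\begin{equation}\label{second}
\sqrt n\,(\wt c\,''-\bar c)=-\cZ(w^{(1)})+\kappa\,\cZ(w^{(2)})+o_P(1),\qquad\wt v\,''=\bar v+\bar D^2/\bar J+o_P(1).
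\end{equation}

\noindent\textbf{Step 4: the case $\lambda_\infty>0$.}
The selection statistic satisfies
\begin{equation}\label{switch}
\wh c(1)-\wh c(2)=2(1-\rho)\re\bar\alpha+O_P(\cK n^{-1/2}),\qquad \lambda_n/K\le\re\bar\alpha\le K\lambda_n .
\end{equation}
So the second estimator is selected with probability tending to one. By Lemma \ref{l:gls}(c) and \eqref{osc}, the averages $\bar v,\bar D,\bar J$ converge in probability to the integrals of $v^*,D^*,J^*$ along $\theta^\infty$.

The same lemma allows us to apply Proposition \ref{p:clt}(b). The pair $(\cZ(w^{(1)}),\cZ(w^{(2)}))$ converges stably to conditionally independent centered normal variables with variances $\int v^*(\theta_t^\infty)dt$ and $\int J^*(\theta_t^\infty)dt$. Now \eqref{goal} follows from \eqref{second} and \eqref{V2}.

\medskip\noindent\textbf{Step 5: the case $\lambda_\infty=0$.}
Here $u_*\to0$. By Lemma \ref{l:low}, $\cV_n\to2\int_0^1(c^\infty_t)^2dt$. By the same lemma and Proposition \ref{p:clt}(b), $\cZ(w^{(0)})$ converges stably to a mixed normal variable with this variance.

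By \eqref{switch}, the first estimator is selected with probability tending to one if $\lambda_nL^8\to0$, and the second if $\lambda_nL^8\to\infty$. In the remaining case, Steps 2 and 3 both apply. It therefore suffices to show that \eqref{first} also holds for $(\wt c\,'',\wt v\,'')$ when $\lambda_nL^8$ is bounded away from zero.

In that case $u_*^4\le K\lambda_n^{1/2}$. Lemma \ref{l:gls}(b) and the Cauchy--Schwarz inequality give
\[
\|w^{(1)}-w^{(0)}\|^2\le K\lambda_n^{1/2},\qquad\kappa^2\bar J=\bar D^2/\bar J\le K\lambda_n^{1/2},\qquad\bar v=2\int_0^1c_t^2dt+o_P(1).
\]
In view of \eqref{second}, it remains to show that $\kappa\cZ(w^{(2)})\to0$ in probability. This needs an argument, because $\kappa$ depends on the whole path.

By Lemma \ref{l:gls}(a), $\|w^{(2)}\|^2\le\bar J$ and $\lambda_n^2/K\le\bar J\le K$. So $\bar J$ lies in one of $O(\log(1/\lambda_n))$ intervals $(2^{j-1},2^j]$, and then $\kappa^2\le K\lambda_n^{1/2}2^{-j}$. For these $j$ we have $2^j\ge L^{-16}/K\gg\cK m^{-1/2}$. Applying Proposition \ref{p:clt}(a) on each interval, we get, for every $x>0$,
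\[
\bP\big(|\kappa\cZ(w^{(2)})|>x\big)\le Kx^{-2}\lambda_n^{1/2}\log(1/\lambda_n)\longrightarrow0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lower}]
Any sequence $P_n\in\cP_n(r)$ can be realized on one space with a common $W$. For large $n$ it satisfies Assumption \ref{as}, with modified constants. Its own bound is equivalent to $V_n$. This follows from the continuity of $I$ along subsequences where $\lambda_n$ has a positive limit, and from Lemma \ref{l:low}(c) along those where $\lambda_n\to0$. Theorem \ref{t:upper} thus gives the last claim.

Suppose that the lower bound fails. Then along some subsequence the risk over $\cP_n(r)$ is eventually below $\bE\cL(N)-\epsilon$, for one $\epsilon>0$ and every $r$. We may assume that $\lambda_n\to\lambda_\infty$ and that $\theta$ converges uniformly to $\theta^\infty$. Let $\cV_\infty=\lim\cV_n$.

Let $\lambda_\infty>0$ and fix $q<1$. By \eqref{V}, there is a Lipschitz direction $(g,y)$ with
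\[
\int_0^1(g_t,y)^\top I(\theta^\infty_t)(g_t,y)\,dt=1,\qquad \int_0^1\ee^\top g_t\,dt\ge q\sqrt{\cV_\infty}.
\]
Consider the submodel
\[
\theta_t+n^{-1/2}\big\{\tau(g_t,y)+T\|g\|_\infty(\ee,0)\big\},\qquad|\tau|\le T .
\]
The last term keeps the variance nonnegative, so the submodel lies in some $\cP_n(r)$. The rescaled increments are independent. Since $\psi_\theta$ is linear in $\eta$, their laws are $P_\theta$ at the interval averages of the coefficients.

By Lemma \ref{l:fisher}, the square-root density is continuously differentiable in $L^2$, uniformly on the relevant compact set, and the scores have bounded fourth moments. The submodel is therefore locally asymptotically normal with information $1$ \cite[Chapter II]{IH}. That is, it converges to the experiment $\cN(\tau,1)$, $|\tau|\le T$. The normalized target is affine in $\tau$, with limiting slope at least $q$. The H\'ajek--Le Cam minimax theorem \cite[Chapter II]{IH}, with $T\to\infty$, bounds the limiting risk below by $\bE\cL(qN)$. Letting $q\to1$ gives a contradiction.

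If $\lambda_\infty=0$, perturb only $c$, in the direction $g^c=2(c^\infty)^2/\sqrt{\cV_\infty}$. The data are then Gaussian increments plus independent noise whose law does not depend on $\tau$. So $T_n$ is a randomized estimator in the Gaussian experiment. That experiment has limiting information $\frac12\int(g^c/c^\infty)^2=1$, and $\int g^c=\sqrt{\cV_\infty}$. The same argument applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:test}]
Part (a) is immediate from Theorem \ref{t:upper}. For (b), take $s_n=h^{1/Y}$. The information $I$ does not depend on $b$, so the normalized bound at $\sigma=0$ is a constant $\cV$. Under the alternative, the parameter $\theta_n$ has $c=\tau\sqrt{\cV/n}$. By continuity, $V_n/V_n^0\to1$, and Theorem \ref{t:upper} gives the limiting power.

For (c), evaluate $I$ at $c=0$ and put $\theta'_n=\theta_n-\tau(n\cV)^{-1/2}I^{-1}(\ee,0)$. This parameter has $c=0$, so it belongs to the null hypothesis. By local asymptotic normality, the log-likelihood ratio of $\theta_n$ to $\theta_n'$ converges under $\theta_n'$ to $\cN(-\tau^2/2,\tau^2)$. The Neyman--Pearson lemma bounds the limiting power by $\Phi(\tau-z)$.
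\end{proof}

\begin{proof}[Proof of Proposition \ref{p:size}]
Take $s_n=\sigma\sqrt h$. Then $c=1$, and $S$ has L\'evy measure $\nu(dx)=\frac a2|x|^{-1-Y}dx$. A direction in $(a,Y)$ has relative derivative of $\nu$ equal to an affine function of $\log|x|$. Choose this function to be $f(x)=1-Y\log(|x|/\tau)$, and let $\dot c$ be the derivative of $c$. For even $j\ge2$,
\[
\kappa_j:=\int_{|x|\le\tau}x^jf\,d\nu=\frac{a\,j\,\tau^{j-Y}}{(j-Y)^2},\qquad\int_{|x|>\tau}f^2d\nu=\frac{a\tau^{-Y}}Y .
\]
Let $\Pi$ be the Poisson measure of the jumps that make up $S$, and let $\mathrm{He}_j$ be the Hermite polynomials. Put
\[
\Xi=\frac{\dot c+\kappa_2}2\,\mathrm{He}_2(G)+\sum_{j\ge4,\ j\text{ even}}\frac{\kappa_j}{j!}\mathrm{He}_j(G)+\int_{|x|>\tau}f\,d(\Pi-\nu).
\]
Since $\bE[\xi(u)\mathrm{He}_j(G)]=(\ii u)^j$, we have
\[
\bE[\xi(u)\Xi]=-\dot cu^2/2-\int(1-\cos ux)f(x)\,\nu(dx).
\]
This is minus the derivative of $\psi_\theta(u)$ in our direction. By \eqref{score} and uniqueness of Fourier transforms, the score in this direction is $\bE[\Xi\mid Z]$. Its variance is at most
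\[
\bE\,\Xi^2=\tfrac12(\dot c+\kappa_2)^2+Q,\qquad Q=\frac{a\tau^{-Y}}Y+\sum_{j\ge4,\ j\text{ even}}\frac{\kappa_j^2}{j!}.
\]
By \eqref{V}, $\cV_n\ge\sup_{\dot c}\dot c^{\,2}/\bE\,\Xi^2=2+\kappa_2^2/Q$. Since $V_n=\sigma^4\cV_n$, this is \eqref{size}.
\end{proof}

\section{Key auxiliary results}\label{a:key}

In this section Assumption \ref{as} and \eqref{tuning} are in force, and $\wh s=s_n$ as in Step 1 above.

\begin{proposition}\label{p:expansion}
There is $\delta'>0$ such that, for large $n$,
\[
\bE\max_{1\le l\le m,\,u\in\cU}\big|\wh\Psi_l(u)-\psi_{\bar\theta_l}(u)+\zeta_l(u)\big|\le n^{-1/2-\delta'} .
\]
\end{proposition}

\begin{proof}
There are $n^{o(1)}$ pairs $(l,u)$, so it is enough to bound each term. Call a quantity \emph{negligible} if its $L^1$ norm is at most $n^{-1/2-\delta'}$ for some $\delta'>0$. Recall that $k^{-3/2}$ and $kh$ are both of order $n^{-3/5}$.

\medskip\noindent\textbf{Step 1: expansion on one block.}
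Let $B$ be a block or half-block covering the time interval $(\tau,\tau']$. Bars denote averages over $B$. Put $H_i=\Psi_i-\psi_{\theta_\tau}$ and $\omega=\sup_{\tau\le t\le\tau'}|\eta_t-\eta_\tau|$. Then $\omega\le K$ and $|H_i|\le KL^2\omega$. By Doob's inequality, $\bE\omega^2\le Kkh$. Let $\epsilon=\omega^2+n^{-1/2-\delta}$. By \eqref{identity},
\[
x:=\wh\phi_B\,e^{\psi_{\theta_\tau}}-1=\bar N-\bar H-\ol{HN}+O(\cK\epsilon).
\]
Between neighboring grid points, $\im\psi_{\theta_\tau}$ changes by at most $KL^{Y-2}$, which tends to zero. Hence, on the event $\{\max_\cU|x|\le1/2\}$ and for large $n$, the logarithms telescope and $\wh\psi_B=\psi_{\theta_\tau}-\Log(1+x)$. Taylor's formula gives
\begin{equation}\label{block}
\wh\psi_B=\bar\Psi-\bar N+\tfrac12\bar N^2+Q_B+\mathrm{Rem}_B,\qquad Q_B=\ol{HN}-\bar H\bar N,
\end{equation}
where
\[
|\mathrm{Rem}_B|\le n^{o(1)}\Big(\epsilon+\max_\cU|\bar N|^3+|\bar N|\,|\ol{HN}|\Big).
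\]
The same bound holds off that event. Indeed, there $\omega^2+\max_\cU|\bar N|^3\ge1/\cK$, while $|\wh\psi_B|\le\log n+\pi L^2$ and the other terms are at most $\cK$.

Burkholder's inequality gives $\bE|\bar N|^4\le\cK k^{-2}$. To bound $\ol{HN}$, split $H_i$ into the predictable part $\psi_{\theta_{t_{i-1}}}-\psi_{\theta_\tau}$ and a remainder with second moment at most $\cK h$. The predictable part gives a martingale average, and we obtain $\bE|\ol{HN}|^2\le\cK h$. Hence $\mathrm{Rem}_B$ is negligible.

Let $\bar N'$ and $\bar N''$ be the averages over the two halves of a block. The jackknife preserves $\bar\Psi-\bar N$ and turns $\frac12\bar N^2$ into $\frac12\bar N'\bar N''$. The last term has conditional mean zero and second moment at most $\cK k^{-2}$. Its average over the $n^{3/5-o(1)}$ blocks of a period is negligible. Similarly,
\[
\bE|Q_B|^2\le\cK\big(h+(kh)^{1/2}k^{-1}\big)=n^{-7/10+o(1)},
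\]
so the average of $Q_B-\bE_\tau Q_B$ is negligible. The average of $\bar\Psi$ over period $l$ is $\psi_{\bar\theta_l}$, by linearity in $\eta$. Only $\bE_\tau Q_B$ remains.

\medskip\noindent\textbf{Step 2: cancellation of the leverage bias.}
The Lipschitz part of $\eta$ contributes at most $\cK kh$ to $Q_B$. Let $M^u=(AM)(u)$. The martingale part of $H_i(u)$ is $\int_\tau^{\tau'}\chi_i\,dM^u$, where $\chi_i(t)=\big((t_i-t)^+/h\big)\wedge1$. The average of the $\chi_i$ over $B$ is $(\tau'-t)/(\tau'-\tau)$. By the It\^o isometry,
\begin{equation}\label{lev}
\bE_\tau Q_B(u)=\frac1{|B|}\,\bE_\tau\int_\tau^{\tau'}\chi(t)\,d[M^u,\cE(u)]_t+O(\cK kh).
\end{equation}
Here the bracket is taken within each sampling interval, and
\[
\chi(t)=\frac{t_i-t}h-\frac{\tau'-t}{\tau'-\tau}\qquad\text{for }t\in(t_{i-1},t_i].
\]
The first term of $\chi$ comes from leverage within an increment, and the second from the logarithm. Both have average $1/2$. Thus $|\chi|\le1$ and $\int_\tau^{\tau'}\chi(t)\,dt=0$.

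The continuous part of the bracket is $\ii u\sqrt n\,\cE_t(u)(A\beta_t)(u)\,dt$. Let $\beta^B$ be the average of $\beta$ over the preceding time interval of the same length as $B$, with $\beta^B=0$ if $\tau=t_k$. If $\beta_t$ is replaced by $\beta^B$, the contribution to \eqref{lev} is exactly zero, because $\bE_\tau\cE_t=1$ and $\int\chi=0$. By Assumption \ref{as}(iii) and Fubini's theorem,
\[
\sum_B\int_\tau^{\tau'}\bE|\beta_t-\beta^B|\,dt\le K(kh)^\delta .
\]
The replacement error, averaged over a period, therefore has $L^1$ norm at most $\cK mn^{-1/2}(kh)^\delta$. This is negligible.

For the jump part of the bracket, let $p=2-\delta$ and let $p'>2$ be the conjugate exponent. We have $|\Delta\cE|\le\cK(|\Delta X/s_n|\wedge1)$. The sum of $(|\Delta X/s_n|\wedge1)^{p'}$ over one sampling interval has expectation at most $K$. By H\"older's inequality, the contribution to \eqref{lev} has $L^1$ norm at most
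\[
\cK k^{-1}(kh)^{1/p}k^{1/p'}=\cK h^{1/p}.
\]
This is negligible since $p<2$.
\end{proof}

\begin{proposition}\label{p:clt}
\begin{itemize}
\item[(a)] For admissible $w$ and all $x,y>0$,
\[
\bP\big(|\cZ(w)|>x,\ \|w\|^2\le y\big)\le x^{-2}\big(y+\cK m^{-1/2}\big).
\]
\item[(b)] Let $w^{[1]},\dots,w^{[q]}$ be admissible, with $\|w^{[j]}\|\le K$ and $w^{[j]}_l\cdot(\ii u)=0$. Suppose that, for every $t\in[0,1]$,
\[
\frac1m\sum_{l\le mt}w_l^{[j]\top}\Sigma(\bar\theta_{l-1})\,w_l^{[j']}\stackrel{\bP}{\longrightarrow}\Upsilon^{jj'}_t ,
\]
where $\Upsilon$ is continuous and adapted. Then $(\cZ(w^{[j]}))_{j\le q}$ converges stably to a vector that is $\cN(0,\Upsilon_1)$ conditionally on $\cF$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\Psi_i'=\Psi_i+\varrho_i$. By \eqref{identity},
\[
(1+N_i(u))(1+N_i(u'))=(1+N_i(u+u'))\,e^{\Psi'_i(u)+\Psi'_i(u')-\Psi'_i(u+u')}.
\]
For $i$ in period $l$, freeze the exponent at $\bar\theta_{l-1}$ and use \eqref{cov} and \eqref{osc}. The conditional covariance matrix of $N_i$ then differs from $\Sigma(\bar\theta_{l-1})$ by at most $\cK m^{-1/2}$ in $L^1$. Hence $\bE\cZ(w)^2\le\bE\|w\|^2+\cK m^{-1/2}$.

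To get (a), set the weights to zero from the first period at which the partial sum defining $\|w\|^2$ exceeds $y$. The new weights are admissible, and Chebyshev's inequality applies.

For (b) we use Jacod's stable limit theorem for martingale difference arrays \cite[Theorem 2.2.15]{JP}. It requires convergence of the conditional covariances, a Lyapunov condition, and asymptotic orthogonality to every bounded martingale. The first condition follows from the estimate above. The second holds because the summands are bounded by $\cK n^{-1/2}$.

For the third, fix one of the weights $w$. Then $\cZ(w)$ is the terminal value of a martingale $\cZ_t$, with $d\cZ_t=\gamma_nw_l\cdot d\cE_t$ on the sampling intervals of period $l$ and $\gamma_n\sim n^{-1/2}$. We have $\bE[\cZ]_1\le K$. For a bounded martingale $U$ we must show that
\[
\sum_{i\le nt}\bE_{t_{i-1}}\big(\Delta_i^n[\cZ,U]\big)\stackrel{\bP}{\longrightarrow}0 .
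\]
The jump part has $L^1$ norm at most
\[
\cK n^{-1/2}\epsilon^{-1}\bE[U]_1+K\Big(\bE\sum(\Delta U)^2\mathbf 1_{\{|\Delta U|\le\epsilon\}}\Big)^{1/2}.
\]
This vanishes when $n\to\infty$ and then $\epsilon\to0$.

For the continuous part, write $d\langle U^c,W\rangle_t=\varphi_tdt$, where $\varphi\in L^2(dt\otimes\bP)$. We have $\cZ^c=\int f\,dW$, with
\[
f_t=\gamma_n\sqrt{nc_t}\;w_l\cdot\big(\ii u\,\cE_t(u)\big)_{u\in\cU},\qquad\bE\int_0^1f_t^2dt\le K .
\]
By this uniform bound and density, we may assume that $\varphi$ is bounded, adapted and uniformly Lipschitz. For $t\in(t_{i-1},t_i]$, freeze $\sqrt{c_t}\,\varphi_t$ at $t_{i-1}$. The frozen term has conditional mean zero, since $\bE_{t_{i-1}}\cE_t=1$ and $w_l\cdot(\ii u)=0$. Hence $\bE|\bE_{t_{i-1}}(f_t\varphi_t)|\le\cK h^{1/4}\to0$.
\end{proof}

\section{Technical lemmas}\label{a:tech}

Let $\Theta$ be the set of parameters with $c\ge0$, $a^\pm>0$ and $Y\in(1,2)$. Derivatives at $c=0$ are one-sided.

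\begin{lemma}\label{l:fisher}
For $\theta\in\Theta$, the law $P_\theta$ has a positive density $p_\theta$ that is continuously differentiable in $\theta$. Let $\ell_\theta=\partial_\theta\log p_\theta$. Uniformly on compact subsets of $\Theta$,
\[
K^{-1}\le(1+|x|)^{1+Y}p_\theta(x)\le K,\qquad|\ell_\theta(x)|\le K\log(2+|x|).
\]
Consequently $\theta\mapsto\sqrt{p_\theta}$ is continuously differentiable in $L^2$, and $I(\theta)$ is finite and continuous. Moreover, $I(\theta)$ is nonsingular, and
\begin{equation}\label{score}
\bE[\xi(u)\ell_\theta(Z)]=-\partial_\theta\psi_\theta(u).
\end{equation}
\end{lemma}

\begin{proof}
Differentiability follows by Fourier inversion. Let $\phi$ be $e^{-\psi_\theta}$ or one of its first derivatives in $\theta$. Away from zero, $\phi$ is smooth with rapidly decaying derivatives. Also $\phi'$ is absolutely continuous, and
\[
|\phi^{(j)}(u)|\le K|u|^{Y-j}\log(2/|u|)\qquad(0<|u|\le1,\ j=2,3).
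\]
For $|x|\ge2$, integrate by parts twice in $\int e^{-\ii ux}\phi(u)du$. Bound the part $|u|\le1/|x|$ directly, and integrate by parts once more on the rest. The result is at most $K|x|^{-1-Y}\log|x|$. The logarithm is absent when $\phi=e^{-\psi_\theta}$.

For the lower bound, split off from $Z$ the compound Poisson sum of the jumps larger than $1$. The rest has bounded second moment. Keeping only the event of exactly one large jump gives $p_\theta(x)\ge|x|^{-1-Y}/K$ for large $|x|$. On bounded sets, use joint continuity and the positivity of stable densities of index greater than $1$.

The continuity claims follow by dominated convergence. Differentiating $\bE e^{\ii uZ}=e^{-\psi_\theta(u)}$ gives \eqref{score}. The functions $\ii u$, $u^2$, $u^Y$, $\ii u^Y$ and $\alpha u^Y\log u$ are linearly independent over $\bR$, so \eqref{score} shows that $I(\theta)$ is nonsingular.
\end{proof}

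In the next two lemmas, $\theta$ satisfies the bounds of Assumption \ref{as}(i), and $\lambda=\lambda_n$. In the first, weights may be supported on any finite set of positive frequencies.

\begin{lemma}\label{l:low}
\begin{itemize}
\item[(a)] If $w\cdot(u^2/2)=1$, then $w^\top\Sigma w=2c^2+\bE(w\cdot\xi+G^2-c)^2$.
\item[(b)] The weights in \eqref{w0} satisfy $A^\top w^{(0)}_u=\ee$ and $w^{(0)}_u\cdot d=0$. For $0<u\le2$ and $w\in\{r_u,w^{(0)}_u\}$,
\[
\bE(w\cdot\xi+G^2-c)^2\le K(u^4+\lambda u^{-4}).
\]
\item[(c)] $2\int_0^1c_t^2dt\le\cV_n\le2\int_0^1c_t^2dt+K\lambda^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from $\bE[\xi(u)(G^2-c)]=-c^2u^2$ and $\bE(G^2-c)^2=2c^2$.

The identities in (b) hold because the polynomial in \eqref{w0} equals $1$ at $x=1$ and has a double zero at $\rho$. For the inequality, write $1+\xi(u)=e^{\ii uG+cu^2/2}\,e^{\ii uS+\alpha u^Y}$. For $u\le8$, the second factor has mean $1$ and variance $e^{2u^Y\re\alpha}-1\le K\lambda$. The real part of the first factor is $1-u^2(G^2-c)/2+O(u^4)$ in $L^2$. This proves the bound for $r_u$, and hence for $w^{(0)}_u$.

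For (c), assume $\lambda>0$. If $c>0$, then \eqref{score} shows that the score for $c$ is $\bE[(G^2-c)/(2c^2)\mid Z]$. Its variance is at most $1/(2c^2)$. Taking $g_t=c_t^2\ee$ and $y=0$ in \eqref{V} gives the lower bound.

Now let $w=w^{(0)}_u$ with $u=\lambda^{1/8}$. For any $(g,y)$, part (b) and \eqref{score} give
\[
|\ee^\top g|=|w\cdot(Ag+yd)|\le(w^\top\Sigma w)^{1/2}\big((g,y)^\top I(g,y)\big)^{1/2}.
\]
Integrating and applying the Cauchy--Schwarz inequality yields $\cV_n\le\int_0^1w^\top\Sigma(\theta_t)w\,dt$. Parts (a) and (b) give the upper bound.
\end{proof}

\begin{lemma}\label{l:gls}
Let $\lambda>0$ and $L\ge8$. The functions in \eqref{weights} have the following properties.
\begin{itemize}
\item[(a)] $F\ge\mathrm{Id}/K$ and $\lambda^2/K\le J\le K$. Also $A^\top w^{(1)}=\ee$ and $A^\top w^{(2)}=0$. The Gram matrix of $(w^{(1)},w^{(2)})$ with respect to $\Sigma_L$ is $\mathrm{diag}(v,J)$.
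\item[(b)] $2c^2\le v\le2c^2+Ku_*^4$, $\ (w^{(1)}-w^{(0)})^\top\Sigma_L(w^{(1)}-w^{(0)})\le Ku_*^4$, and $D^2\le Ku_*^4J$.
\item[(c)] As $L\to\infty$, uniformly on compact subsets of $\Theta$, we have $(v,D,J)\to(v^*,D^*,J^*)$. The Gram matrix of $(w^{(1)},w^{(2)})$ with respect to $\Sigma$ converges uniformly to $\mathrm{diag}(v^*,J^*)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the formula
\begin{equation}\label{dual}
z^\top\Sigma_L^{-1}z=\sup_w\,\{2w\cdot z-w^\top\Sigma_Lw\}.
\end{equation}

(a) Restricting $w$ in \eqref{dual} to the frequencies $1$ and $2$ gives $F\ge\mathrm{Id}/K$. The identities follow by substitution. If $A^\top w=0$, then $w\cdot d=w^\top\Sigma_Lw^{(2)}$, and so
\begin{equation}\label{CS}
(w\cdot d)^2\le J\;w^\top\Sigma_Lw .
\end{equation}
Let $w$ be supported on $\{1,2,4\}$, with $w(2^j)$ equal to the coefficient of $x^j$ in $(x-4)(x-2^Y)$. Then $A^\top w=0$, $w^\top\Sigma_Lw\le K$, and $|w\cdot d|=2^Y(4-2^Y)(\log2)\re\alpha$. Hence $J\ge\lambda^2/K$.

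For the upper bound, note that $S'=\lambda^{-1/Y}S$ has parameter $\theta'=(0,0,\alpha/\lambda,Y)$, which lies in a compact subset of $\Theta$. Let $\ell'$ be the score of $S'$ for the index. By \eqref{score} at $\theta'$ and frequency $\lambda^{1/Y}u$,
\[
\bE[\xi(u)\ell']=-d(u)-\alpha u^Y\log\lambda^{1/Y}.
\]
The weight $w^{(2)}$ annihilates the last term. Thus $J=-\bE[(w^{(2)}\cdot\xi)\ell']\le K\sqrt J$, and $J\le K$.

(b) Lemma \ref{l:low}(a) gives $v\ge2c^2$. We have $u_*\ge\lambda^{1/8}\vee L^{-1}$ and $|w^{(0)}|^2\le Ku_*^{-4}$. By Lemma \ref{l:low}, it follows that $w^{(0)\top}\Sigma_Lw^{(0)}\le2c^2+Ku_*^4$. Since $w^{(0)\top}\Sigma_Lw^{(1)}=v$,
\[
0\le(w^{(1)}-w^{(0)})^\top\Sigma_L(w^{(1)}-w^{(0)})=w^{(0)\top}\Sigma_Lw^{(0)}-v\le Ku_*^4 .
\]
This proves the first two claims. For the third, $D=(w^{(1)}-w^{(0)})\cdot d$ and $A^\top(w^{(1)}-w^{(0)})=0$, so \eqref{CS} applies.

(c) Put $\dot\psi=(A,d)$ and $I_L=\dot\psi^\top\Sigma_L^{-1}\dot\psi$. By \eqref{dual} and \eqref{score}, for $x\in\bR^5$,
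\[
x^\top I_Lx=x^\top Ix-\inf_w\big\{\bE(w\cdot\xi+x^\top\ell_\theta)^2+L^{-8}|w|^2\big\},
\]
and the infimum is attained at $w=\Sigma_L^{-1}\dot\psi x$.

The grids $\cU$ increase to the positive dyadic rationals. Centered trigonometric polynomials with these frequencies are dense among the centered functions in $L^2(P_\theta)$. Indeed, if a centered $f$ is orthogonal to all of them, then the continuous Fourier transform of $fp_\theta$ vanishes on a dense set, so $f=0$.

Thus $x^\top I_Lx$ increases to $x^\top Ix$. Both are continuous in $\theta$, so the convergence is uniform on compact sets by Dini's theorem. The quantities $v,D,J$ are the same functions of $I_L$ as $v^*,D^*,J^*$ are of $I$. This gives the first claim.

Finally, $w^{(1)}$ and $w^{(2)}$ have the form $\Sigma_L^{-1}\dot\psi x$ with $x$ bounded. The last display shows that $L^{-8}|w^{(j)}|^2\le x^\top(I-I_L)x\to0$. Together with (a), this gives the second claim.
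\end{proof}

\end{document}
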